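\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FP}{\mathtt{FP}}
\newcommand{\F}{\mathtt{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\E}{\mathrm{E}}
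\newcommand{\St}{\mathrm{St}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Finiteness properties and Higman embeddings\\ of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Higman's embedding theorem was recently extended to all the finiteness properties $\F_n$, using overgroups that contain every finitely presented group. We prove an embedding theorem within the class of linear groups: for every finite $n$, every finitely generated linear group embeds into a group of type $\F_n$ that is linear over the same field. This fails for $n=\infty$. The main step determines the finiteness properties of large matrix groups over an arbitrary finitely generated commutative ring $R$: for $m$ large, $\GL_m(R)$ is of type $\F_n$ if and only if $K_1(R),\dots,K_n(R)$ are finitely generated. In particular $\SL_m(\Z[t_1,\dots,t_r])$ is of type $\F_n$ for all large $m$, and Bass's finite generation conjecture is equivalent to a statement about finiteness properties of groups.
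\end{abstract}

\section{Introduction}

\begin{theorem}[Higman \cite{higman}]
A finitely generated group is a subgroup of a finitely presented group exactly when it has a recursive presentation.
\end{theorem}

Finite presentability is the case $n=2$ of \emph{type $\F_n$}, which asks for a classifying space with finite $n$-skeleton. The homological counterpart, \emph{type $\FP_n$}, asks for a free resolution of the trivial module $\Z$ that is finitely generated through degree $n$. Leary embedded every countable group into a group of type $\FP_2$ \cite{leary}. Fournier-Facio and Zaremsky studied whether the theorems of Higman and Leary persist in higher degrees, and showed that the rope trick underlying both cannot reach type $\FP_3$ \cite{FFZ}. Soon afterwards, Bartholdi and Mikhailov proved both theorems in every finite degree \cite{BM}, and OpenAI constructed a group of type $\F_\infty$ containing all finitely presented groups \cite{OAI}. The appendix of \cite{BM} treats type $\FP_\infty$.

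\medskip

These overgroups are universal, so they retain nothing of the group one started with. If that group is a group of matrices, one would like the overgroup to be one too.

\begin{question}\label{q:linear}
Does every finitely generated linear group embed into a linear group of type $\F_3$? Of type $\F_n$, for any given $n$?
\end{question}

Over global fields the answer comes from arithmetic groups: $\SL_m(\Z[1/N])$ is of type $\F_\infty$ \cite{BS}, and $\SL_m(\mathbb F_q[t])$ is of type $\F_{m-2}$ \cite{BKW}. Both proofs use the fact that the group is a lattice, and this is not available over larger fields. The first test case is $\SL_m(\Z[t])$. It is finitely presented for large $m$ \cite{RS}, and Bux, Mohammadi and Wortman proved that it is not of type $\FP_{m-1}$ \cite{BMW}. To our knowledge it was not known to be of type $\FP_3$ for any $m\geq2$.

Our first result answers Question~\ref{q:linear} over every field.

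\begin{thmA}\label{thm:embedding}
Let $K$ be a field and let $n\in\N$. Every finitely generated subgroup of $\GL_d(K)$ embeds into a subgroup of type $\F_n$ of $\GL_m(K)$, for some $m$.

The same statement holds for $n=\infty$ if and only if $K$ is algebraic over its prime field.
\end{thmA}

We deduce this from a theorem about matrix groups over rings. Write $\E_m(R)\leq\GL_m(R)$ for the subgroup generated by the elementary matrices $e_{ij}(x)$, and $K_i(R)$ for Quillen's $K$-groups. A group of type $\FP_n$ has finitely generated homology through degree $n$, so by homological stability the $K$-groups give an obstruction to finiteness properties of $\GL_m(R)$. In general, finitely generated homology is far weaker than type $\FP_n$. Our main result says that for large $m$ there is nevertheless no other obstruction.

\begin{thmA}\label{thm:K}
Let $R$ be a commutative ring generated by $r\geq1$ elements, let $n\geq2$, and let $m\geq n^{3r+1}+n+r+6$. The following are equivalent.
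\begin{enumerate}
\item $\E_m(R)$ is of type $\F_n$.
\item $\E_m(R)$ is of type $\FP_n$.
\item $K_i(R)$ is finitely generated for $2\leq i\leq n$.
\end{enumerate}
The same holds for $\GL_m(R)$, with $1\leq i\leq n$ in the third condition.
\end{thmA}

The ring need not be regular, or even reduced. When the $K$-groups are known, we get unconditional statements.

\begin{corA}\label{cor:poly}
Let $\mathcal O$ be $\Z[1/N]$, where $N\geq1$, or a finite field. For all $n,r,s\geq0$, the group
\[\SL_m\big(\mathcal O[t_1,\dots,t_r,u_1^{\pm1},\dots,u_s^{\pm1}]\big)\]
is of type $\F_n$ for all sufficiently large $m$.
\end{corA}

In particular, every finite-index subgroup of such a group has finitely generated integral homology through degree $n$. In the other direction, Bass's conjecture \cite{bass:problems} predicts that all the groups $K_i(R)$, $i\geq0$, are finitely generated when $R$ is a regular finitely generated commutative ring. Theorem~\ref{thm:K} translates it into geometric group theory.

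\begin{corA}\label{cor:bass}
Bass's conjecture holds if and only if, for every regular finitely generated commutative ring $R$ and every $n\in\N$, the group $\GL_m(R)$ is of type $\F_n$ for all sufficiently large $m$.
\end{corA}

The statement about finite presentability in Theorem~\ref{thm:K} is classical: the Steinberg group $\St_m(R)$ is finitely presented \cite{RS,KMc}, and is a central extension of $\E_m(R)$ by $K_2(R)$. The case $n=2$ of Theorem~\ref{thm:embedding} follows from this by the elementary reduction in Section~\ref{sec:embedding}. The new content lies in degrees $n\geq3$, where there is no Steinberg group to work with.

\medskip

We replace it by a higher version of the centrality of $K_2$. Suppose that $\E_m(R)$ is of type $\FP_k$, and consider the module of $k$-cycles in a finite partial resolution. We show that, modulo a finitely generated submodule, the group acts trivially on this module. Finite generation of $H_{k+1}$ then gives type $\FP_{k+1}$. As in the usual proof that $K_2$ is central \cite[Theorem~5.1]{milnor}, we first confine the cycles to an upper left block, and then show that they are fixed by the two adjacent blocks of unipotent matrices. The key point is that each unipotent block, though usually not finitely generated, is contained in the image of a metabelian group of type $\F_n$ on which the upper left block acts.

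These metabelian groups are built in Section~\ref{sec:metabelian}, by a method going back to Baumslag \cite{baumslag}; closely related groups with higher finiteness properties appear in \cite{KdS,KMu}. Section~\ref{sec:criterion} contains a general criterion for type $\FP_{k+1}$. It uses the device, taken from \cite{BM}, of comparing maps between cycle modules modulo finitely generated submodules. Theorem~\ref{thm:K} and its corollaries are proved in Section~\ref{sec:rings}, and Theorem~\ref{thm:embedding} in Section~\ref{sec:embedding}.

\section{Metabelian groups of type $\F_n$}\label{sec:metabelian}

Fix $n\geq2$ and $r\geq1$. Let $\ell_1,\dots,\ell_n$ be the first $n$ primes, and set
\[p_i=1+t+\dots+t^{\ell_i-1}\in\Z[t],\qquad f=p_1\cdots p_n.\]
The polynomials $p_i$ are monic. They are pairwise comaximal in $\Z[t]$, as one sees by running the Euclidean algorithm on $\ell_i$ and $\ell_j$.

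\begin{definition}[The ring $M$ and the group $Q$]\label{def:MQ}
Let $A=\Z[t,1/f]$, and let $U\cong\Z^n$ be the subgroup of $A^\times$ generated by $p_1,\dots,p_n$. Let $M=A^{\otimes r}$, the tensor product being over $\Z$, and let $Q=U^r\leq M^\times$.
\end{definition}

A polynomial ring over $\Z$ has only the units $\pm1$. The next lemma lets us use the group $Q$ all the same, at the cost of passing to matrices.

\begin{lemma}\label{lem:free}
The ring $M$ is a free module of finite rank $b$ over a polynomial subring $\Z[y_1,\dots,y_r]$, where $4\leq b\leq n^{3r}$.
\end{lemma}

\begin{proof}
Setting $y=t+1/f$ gives
\[A\cong\Z[y][t]\big/\big((t-y)f(t)+1\big).\]
The relation is monic in $t$, so $A$ is free over $\Z[y]$ of rank $1+\deg f$. Hence we may take $b=(1+\deg f)^r$. The standard estimate $\ell_i\leq i^2+1$ gives $4\leq1+\deg f\leq n^3$.
\end{proof}

We use the following form of Brown's criterion \cite[Propositions~1.1 and~3.1]{brown87}: a group is of type $\F_n$ if it acts on an $(n-1)$-connected simplicial complex with finitely many orbits of simplices, and with simplex stabilisers of type $\F_n$. We identify posets with their order complexes.

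\begin{lemma}\label{lem:onevariable}
Let $\Gamma$ be a group, and let $V$ be a $\Z\Gamma$-module such that $V^j\rtimes\Gamma$ is of type $\F_n$ for all $j\geq0$. Then $(V\otimes A)^j\rtimes(\Gamma\times U)$ is of type $\F_n$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Replacing $V$ by $V^j$, we may assume that $j=1$. Order $\Z^{n+1}$ coordinatewise. For $D=(D_0,\dots,D_n)\in\Z^{n+1}$, define
\[\deg D=D_0+\sum_{i=1}^nD_i\deg p_i,\qquad
L(D)=\Big\{\frac{h}{p_1^{D_1}\cdots p_n^{D_n}}\ \Big|\ h\in\Z[t],\ \deg h\leq\deg D\Big\}.\]
These are free abelian groups of finite rank, which increase with $D$ and exhaust $A$. Since the $p_i$ are monic, each inclusion $L(D)\subseteq L(D')$ for $D\leq D'$ splits. We may therefore regard $V\otimes L(D)$ as a subgroup of $V\otimes A$. Let $p_i\in U$ act on $\Z^{n+1}$ by subtracting $1$ from $D_i$ and adding $\deg p_i$ to $D_0$. Then $uL(D)=L(uD)$ for $u\in U$, and $U$ acts freely and transitively on the elements of any given degree.

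Let $\mathcal P$ be the poset of pairs $(D,c)$, where $\deg D\geq0$ and $c$ is a coset of $V\otimes L(D)$ in $V\otimes A$. Here $(D,c)\leq(D',c')$ if $D\leq D'$ and $c\subseteq c'$. This poset is directed, hence contractible. Let $\mathcal P_e$ be the subposet where $\deg D\leq e$. The group $(V\otimes A)\rtimes(\Gamma\times U)$ acts on $\mathcal P_e$ with finitely many orbits of vertices, and each vertex has finitely many vertices above it. So there are finitely many orbits of simplices. The stabiliser of a simplex is that of its least vertex, which is conjugate to some $(V\otimes L(D))\rtimes\Gamma$ and so is of type $\F_n$. It remains to find an $e$ for which $\mathcal P_e$ is $(n-1)$-connected.

For $J\subseteq\{0,\dots,n\}$, let $\one_J\in\Z^{n+1}$ be its indicator vector, and let $\one=(1,\dots,1)$. Suppose that $e\geq\deg\one$. The complex $\mathcal P_e$ is obtained from $\mathcal P_{e-1}$ by coning off the poset of elements strictly below $(D,c)$, for each $(D,c)$ with $\deg D=e$. Replacing $D'$ by $\max(D',D-\one)$, and enlarging the coset accordingly, deformation retracts this poset onto the subposet $\Lambda$ of those pairs $(D-\one_J,c')$ with $J\neq\emptyset$ and $c'\subseteq c$.

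Identify $L(D)$ with the polynomials $h$ of degree at most $e$, and consider
\[L(D)\longrightarrow\Z\oplus\bigoplus_{i=1}^n\Z[t]/(p_i),\qquad h\longmapsto\big(\text{coefficient of }t^e,\ h\bmod p_1,\dots,h\bmod p_n\big).\]
As $e>\deg f$, this is surjective by the Chinese remainder theorem, and it splits because the target is free abelian. Moreover, $L(D-\one_J)$ is the common kernel of the components indexed by $J$. Thus a coset $c'\subseteq c$ of $V\otimes L(D-\one_J)$ is specified by choosing, independently for each $i\in J$, a coset of $V\otimes L(D-\one_{\{i\}})$ in $c$. In other words, $\Lambda$ is the face poset of a join of $n+1$ non-empty discrete sets, so it is $(n-1)$-connected.

It follows that the inclusion $\mathcal P_{\deg\one}\subseteq\mathcal P$ is $n$-connected, and so $\mathcal P_{\deg\one}$ is $(n-1)$-connected.
\end{proof}

\begin{proposition}\label{prop:metabelian}
For every finitely generated $M$-module $W$, the group $W\rtimes Q$ is of type $\F_n$.
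\end{proposition}

\begin{proof}
Start with $\Gamma=1$ and $V=\Z$, and apply Lemma~\ref{lem:onevariable} $r$ times. This proves the statement when $W$ is free.

In general, since $M$ is Noetherian, $W$ has a resolution by finitely generated free $M$-modules. The Dold--Kan correspondence turns it into a simplicial $M$-module $W_\bullet$, with each $W_j$ finitely generated and free, and a weak equivalence from $W_\bullet$ to the constant simplicial module $W$. Then $W_\bullet\rtimes Q\to W\rtimes Q$ is a weak equivalence of simplicial groups. Consequently the fat realisation of the simplicial space $j\mapsto B(W_j\rtimes Q)$ is a classifying space for $W\rtimes Q$. It is built by successively attaching $B(W_j\rtimes Q)\times\Delta^j$ along $B(W_j\rtimes Q)\times\partial\Delta^j$. Up to homotopy equivalence, we may replace each $B(W_j\rtimes Q)$ by a complex with finite $n$-skeleton. The $j$-th step only adds cells of dimension at least $j$, so the resulting complex has finite $n$-skeleton.
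\end{proof}

\section{From homology to type $\FP_{k+1}$}\label{sec:criterion}

Fix $k\geq1$ throughout this section. For each group $G$ of type $\FP_k$, choose an exact sequence
\[0\to\Omega(G)\to F_k\to\dots\to F_0\to\Z\to0\]
in which the $F_i$ are finitely generated free $\Z G$-modules. If $\Omega(G)$ is finitely generated, then $G$ is of type $\FP_{k+1}$. We call a subset of $\Omega(G)$ \emph{small} if it lies in a finitely generated submodule.

A homomorphism $\varphi\colon G\to G'$ between two such groups lifts to an augmentation-preserving $\varphi$-semilinear chain map $F_*\to F'_*$. We call its restriction $\varphi_*\colon\Omega(G)\to\Omega(G')$ a \emph{lift} of $\varphi$. Lifts send small sets to small sets, and a composition of lifts is a lift of the composition. The following is observed for endomorphisms in \cite[Section~2]{BM}.

\begin{lemma}\label{lem:lifts}
The difference of two lifts of $\varphi$ has small image.
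\end{lemma}

\begin{proof}
Let $\alpha,\beta\colon F_*\to F'_*$ be the two chain maps. The usual construction gives semilinear maps $\sigma_j\colon F_j\to F'_{j+1}$ for $j<k$, such that $\alpha-\beta=\partial\sigma+\sigma\partial$ in degrees less than $k$. The semilinear map $\alpha_k-\beta_k-\sigma_{k-1}\partial$ sends $F_k$ into $\Omega(G')$, and it agrees with $\alpha_k-\beta_k$ on $\Omega(G)$. Its image is small because $F_k$ is finitely generated.
\end{proof}

In particular, the comparison maps between two choices of $\Omega(G)$ are mutually inverse up to maps with small image. So the conclusions of the next two lemmas do not depend on the chosen resolutions or lifts, and we are free to prove them for convenient choices.

\begin{lemma}\label{lem:normal}
Let $N$ be a normal subgroup of $P$. Suppose that $N$ is of type $\FP_{k+1}$ and $P/N$ is of type $\FP_k$. Then $P$ is of type $\FP_k$, and the set $\{xz-z\mid x\in N,\ z\in\Omega(P)\}$ is small.
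\end{lemma}

\begin{proof}
Let $\overline F$ be the complex $\overline F_k\to\dots\to\overline F_0$ chosen for $P/N$. The $\Z P$-module $\Z[P/N]$ is induced from the trivial $\Z N$-module, so it is of type $\FP_{k+1}$, and hence so is each $\overline F_i$. Resolving the $\overline F_i$ and taking iterated mapping cones, we obtain a quasi-isomorphism $C\to\overline F$, where $C$ is a non-negatively graded complex of free $\Z P$-modules that are finitely generated through degree $k+1$.

We have $H_0(C)=\Z$ and $H_j(C)=0$ for $0<j<k$. So $P$ is of type $\FP_k$, and we may take $\Omega(P)=\ker(C_k\to C_{k-1})$. Now $\partial C_{k+1}$ is finitely generated, and $N$ acts trivially on
\[\Omega(P)/\partial C_{k+1}=H_k(C)\cong H_k(\overline F).\qedhere\]
\end{proof}

\begin{definition}
Let $H\leq G$ be groups of type $\FP_k$, with inclusion $\iota$. We say that $H$ \emph{carries the $k$-cycles} of $G$ if the $\Z G$-module $\Omega(G)$ is generated by $\iota_*\Omega(H)$ together with a finite set.
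\end{definition}

This relation is transitive, since lifts preserve small sets. It can be verified by an argument familiar from homological stability.

\begin{lemma}\label{lem:carry}
Let $G$ act on a $k$-connected semi-simplicial set $X$, transitively on the $p$-simplices for each $p\leq k+1$. Suppose that a vertex stabiliser $H$ is of type $\FP_k$, and that the stabiliser of a $p$-simplex is of type $\FP_{k+1-p}$ for $1\leq p\leq k$. Then $G$ is of type $\FP_k$, and $H$ carries the $k$-cycles of $G$.
\end{lemma}

\begin{proof}
Let $J$ be the kernel of the augmentation $\Z[G/H]\to\Z$. There is an exact sequence
\[C_{k+1}(X)\to\dots\to C_1(X)\to J\to0,\]
in which $C_p(X)$ is a $\Z G$-module of type $\FP_{k+1-p}$. By dimension shifting, $J$ is of type $\FP_k$. Let $S_k\to\dots\to S_0$ be a partial resolution of $J$ by finitely generated free modules. Let $T_k\to\dots\to T_0$ be the partial resolution of $\Z[G/H]$ induced from the one chosen for $H$, so that $H_k(T)=\Z G\otimes_{\Z H}\Omega(H)$.

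Lift the inclusion $J\to\Z[G/H]$ to a chain map $S\to T$, and let $C$ be its mapping cone. This is a complex of finitely generated free modules. The map $H_j(S)\to H_j(T)$ is injective for $j=0$, and both groups vanish for $0<j<k$. The long exact sequence therefore shows that $H_0(C)=\Z$, that $H_j(C)=0$ for $0<j<k$, and that $H_k(T)\to H_k(C)$ is surjective. So we may take $\Omega(G)=\ker(C_k\to C_{k-1})$, and this module is generated by the image of $\Omega(H)$ together with $\partial C_{k+1}$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $H\leq G$ be groups of type $\FP_k$. Suppose that the following hold.
\begin{enumerate}
\item $H$ carries the $k$-cycles of $G$.
\item There are finitely many homomorphisms $\varphi_s\colon N_s\rtimes H\to G$, each extending the inclusion of $H$, such that every $N_s$ is of type $\FP_{k+1}$ and the subgroups $\varphi_s(N_s)$ generate $G$.
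\item $H_{k+1}(G;\Z)$ is finitely generated.
\end{enumerate}
Then $G$ is of type $\FP_{k+1}$.
\end{proposition}

\begin{proof}
Let $\iota\colon H\to G$ and $\iota_s\colon H\to N_s\rtimes H$ be the inclusions. By Lemma~\ref{lem:lifts}, the lifts $\iota_*$ and $(\varphi_s)_*(\iota_s)_*$ differ by a map with small image. Applying Lemma~\ref{lem:normal} to $N_s\rtimes H$, we deduce that
\[\{\varphi_s(x)\,\iota_*z-\iota_*z\mid x\in N_s,\ z\in\Omega(H)\}\]
is small for each $s$. Choose a finitely generated submodule $\Sigma\leq\Omega(G)$ that contains these finitely many sets, as well as the finite set from the first hypothesis.

In $\Omega(G)/\Sigma$, the image of $\Omega(H)$ is fixed pointwise by each $\varphi_s(N_s)$, and hence by $G$. It also generates this module. So $G$ acts trivially on $\Omega(G)/\Sigma$, which is therefore a quotient of the group of coinvariants $\Omega(G)_G$. There is an exact sequence \cite[Section~II.5]{brown}
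\[0\to H_{k+1}(G;\Z)\to\Omega(G)_G\to(F_k)_G,\]
so $\Omega(G)_G$ is a finitely generated abelian group by the third hypothesis. Hence $\Omega(G)$ is a finitely generated module.
\end{proof}

\section{Finiteness properties of matrix groups}\label{sec:rings}

We now turn to Theorem~\ref{thm:K}. Let $R$, $r$ and $n$ be as in its statement, and keep $M$, $Q$ and $b$ from Section~\ref{sec:metabelian}. We view $R$ as a quotient of the polynomial subring $\Z[y_1,\dots,y_r]\leq M$ of Lemma~\ref{lem:free}. In particular $R$ is Noetherian, and $\dim R\leq r+1$. We abbreviate $\E_m(R)$ to $\E_m$.

Let $X_m$ be the semi-simplicial set of \emph{split unimodular sequences}. Its $p$-simplices are the sequences $(v_0,\lambda_0),\dots,(v_p,\lambda_p)$, where $v_i\in R^m$, $\lambda_i\in\mathrm{Hom}_R(R^m,R)$, and $\lambda_i(v_j)=\delta_{ij}$. Face maps delete a pair.

We collect the classical stability theorems that we need. For convenience they are stated in one common range, which is smaller than those in the references.

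\begin{theorem}\label{thm:stability}
Let $k\geq1$ and $m\geq3k+\dim R+5$.
\begin{enumerate}
\item\label{st:K1} The map $\GL_m(R)\to K_1(R)$ is surjective, with kernel $\E_m$ \cite{bass:stable,vaserstein}.
\item\label{st:K2} The kernel of $\St_m(R)\to\E_m$ is isomorphic to $K_2(R)$ \cite{vdK:K2}.
\item\label{st:homology} For $j\leq k$, the maps $H_j(\E_m;\Z)\to H_j(\E_\infty(R);\Z)$ and $H_j(\GL_m(R);\Z)\to H_j(\GL_\infty(R);\Z)$ are isomorphisms \cite{vdK:homology}.
\item\label{st:connected} $X_m$ is $k$-connected \cite{charney}; see also \cite[Section~5.3]{RWW}.
\item\label{st:transitive} For $p\leq k+1$, the group $\E_m$ acts transitively on the $p$-simplices of $X_m$, with stabilisers conjugate to the upper left block $\E_{m-p-1}$.
\end{enumerate}
\end{theorem}

Let us recall how the last item follows. For a $p$-simplex, the module $\bigcap_i\ker\lambda_i$ is stably free of rank $m-p-1>\dim R$, hence free by Bass's cancellation theorem \cite{bass:stable}. So $\GL_m(R)$ acts transitively, with stabiliser $\GL_{m-p-1}(R)$. Item~\ref{st:K1} holds in all ranks at least $\dim R+2$. Hence this stabiliser maps onto $\GL_m(R)/\E_m$, and meets $\E_m$ in $\E_{m-p-1}$.

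\medskip

The next lemma provides the second hypothesis of Proposition~\ref{prop:criterion}.

\begin{lemma}\label{lem:blocks}
Let $a\geq r+3$ and $m\geq a+b$. There are finitely many homomorphisms $\varphi_s\colon N_s\rtimes\E_a\to\E_m$, each extending the upper left inclusion of $\E_a$, such that every $N_s$ is of type $\F_n$ and the subgroups $\varphi_s(N_s)$ generate $\E_m$.
\end{lemma}

\begin{proof}
Choose a basis of $M$ over $\Z[y_1,\dots,y_r]$. Multiplication in $M$ gives ring homomorphisms
\[\rho\colon M\longrightarrow\mathrm{Mat}_{b\times b}(\Z[y_1,\dots,y_r])\longrightarrow\mathrm{Mat}_{b\times b}(R),\]
under which each $y_i$ goes to the corresponding scalar matrix. The induced map $Q\to K_1(R)$ factors through $K_1(\Z[y_1,\dots,y_r])=\{\pm1\}$. So its kernel $Q_0$ has index at most $2$ in $Q$.

Let $W^+=\mathrm{Mat}_{a\times b}(R)$ and $W^-=\mathrm{Mat}_{b\times a}(R)$. Since $M$ is commutative, these are $M$-modules under right and left multiplication by $\rho$, respectively. They are finitely generated, already over $\Z[y_1,\dots,y_r]$. Form the semidirect products $N^\pm=W^\pm\rtimes Q_0$, where $q\in Q_0$ acts by $w\mapsto w\rho(q)^{-1}$ on $W^+$, and by $w\mapsto\rho(q)w$ on $W^-$. Inversion is an automorphism of $Q_0$, so each $N^\pm$ is isomorphic to a finite-index subgroup of a group as in Proposition~\ref{prop:metabelian}. Thus both are of type $\F_n$.

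Let $g\in\E_a$ act by $w\mapsto gw$ on $W^+$, by $w\mapsto wg^{-1}$ on $W^-$, and trivially on $Q_0$. Left and right multiplication commute, so this defines actions on $N^\pm$ by automorphisms. We obtain homomorphisms $N^\pm\rtimes\E_a\to\GL_{a+b}(R)$, given respectively by
\[(w,q,g)\mapsto\begin{pmatrix}1&w\\0&1\end{pmatrix}\begin{pmatrix}g&0\\0&\rho(q)\end{pmatrix},
\qquad
(w,q,g)\mapsto\begin{pmatrix}1&0\\w&1\end{pmatrix}\begin{pmatrix}g&0\\0&\rho(q)\end{pmatrix}.\]
Their images lie in $\E_{a+b}$, by the choice of $Q_0$ and Theorem~\ref{thm:stability}(\ref{st:K1}).

For each $b$-element subset of $\{a+1,\dots,m\}$, embed $\E_{a+b}$ into $\E_m$ using the first $a$ coordinates together with that subset. Let the $\varphi_s$ be the resulting compositions. The subgroups $\varphi_s(N_s)$ between them contain $e_{ij}(x)$ and $e_{ji}(x)$, for all $i\leq a<j$ and $x\in R$. Every other elementary matrix is a commutator of two of these.
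\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
For $1\leq k\leq n$, set
\[m_k=k(b+1)+r+6.\]
Since $b\geq4$, we have $m_k\geq3k+\dim R+5$. Since $b\leq n^{3r}$, it suffices to prove the theorem for $m\geq m_n$.

The space $B\E_\infty(R)^+$ is simply connected, has the homology of $\E_\infty(R)$, and has homotopy groups $K_i(R)$ for $i\geq2$ \cite[Section~IV.1]{weibel}. By Serre's theorem on finitely generated homotopy groups, the third condition of Theorem~\ref{thm:K} is thus equivalent to:
\begin{equation}\label{eq:homology}
H_j(\E_\infty(R);\Z)\text{ is finitely generated for all }j\leq n.
\end{equation}
Type $\F_n$ implies type $\FP_n$, and this implies \eqref{eq:homology} by Theorem~\ref{thm:stability}(\ref{st:homology}). So assume \eqref{eq:homology}. We prove by induction on $k\leq n$ that
\begin{center}
$\E_m$ is of type $\FP_k$ for all $m\geq m_k$.
\end{center}
For $k=1$, the relations $[e_{ij}(x),e_{jl}(x')]=e_{il}(xx')$ show that $\E_m$ is generated by the finitely many $e_{ij}(x)$ with $x\in\{1,y_1,\dots,y_r\}$.

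Suppose the claim holds for $1,\dots,k$, where $k<n$. Put $a=m_k+1$. For any $m'>a$, consider the action of $\E_{m'}$ on $X_{m'}$. By Theorem~\ref{thm:stability}, the space is $k$-connected, and the action is transitive on $p$-simplices for $p\leq k+1$. The vertex stabiliser $\E_{m'-1}$ is of type $\FP_k$. For $1\leq p\leq k$ we have
\[m'-p-1\geq m_k+1-p\geq m_{k+1-p},\]
so the stabiliser of a $p$-simplex is of type $\FP_{k+1-p}$. By Lemma~\ref{lem:carry}, $\E_{m'-1}$ carries the $k$-cycles of $\E_{m'}$.

Now let $m\geq m_{k+1}=a+b$. We check the hypotheses of Proposition~\ref{prop:criterion} for $\E_a\leq\E_m$, both of which are of type $\FP_k$.
\begin{enumerate}
\item By transitivity, $\E_a$ carries the $k$-cycles of $\E_m$.
\item Lemma~\ref{lem:blocks} provides the homomorphisms $\varphi_s$, since $k+1\leq n$.
\item $H_{k+1}(\E_m;\Z)$ is finitely generated, by \eqref{eq:homology} and Theorem~\ref{thm:stability}(\ref{st:homology}).
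\end{enumerate}
So $\E_m$ is of type $\FP_{k+1}$, which completes the induction.

Let $m\geq m_n$. By Hilbert's basis theorem, $R$ is finitely presented as a ring, so $\St_m(R)$ is a finitely presented group \cite[Theorem~3]{KMc}. As $K_2(R)$ is finitely generated, $\E_m$ is finitely presented by Theorem~\ref{thm:stability}(\ref{st:K2}). A finitely presented group of type $\FP_n$ is of type $\F_n$ (see \cite[Lemma~2.1]{FFZ}), so this proves the theorem for $\E_m$.

Finally, consider $\GL_m(R)$. If $K_1(R),\dots,K_n(R)$ are finitely generated, then it has the normal subgroup $\E_m$ of type $\F_n$, with finitely generated abelian quotient $K_1(R)$. So it is of type $\F_n$. Conversely, if it is of type $\FP_n$, then $B\GL_\infty(R)^+$ has finitely generated homology through degree $n$, by Theorem~\ref{thm:stability}(\ref{st:homology}). This is a connected $H$-space, so Serre's theorem applies to it as well, and $K_1(R),\dots,K_n(R)$ are finitely generated.
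\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
The groups $K_i(\mathcal O)$ are finitely generated for all $i\geq0$. This is due to Quillen for finite fields \cite{quillen:finite} and for $\Z$ \cite{quillen:integers}, and it follows for $\Z[1/N]$ from the localisation sequence. For a regular Noetherian ring $S$, we have $K_i(S[t])\cong K_i(S)$ and $K_i(S[u^{\pm1}])\cong K_i(S)\oplus K_{i-1}(S)$, where $K_{-1}(S)=0$ \cite{quillen:higher}. So the ring $R$ in the statement has finitely generated $K$-groups, and $\E_m(R)$ is of type $\F_n$ for large $m$ by Theorem~\ref{thm:K}. The quotient $\SL_m(R)/\E_m(R)$ is a subgroup of the finitely generated abelian group $K_1(R)$, so $\SL_m(R)$ is of type $\F_n$ too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bass}]
By Theorem~\ref{thm:K}, the condition on the groups $\GL_m(R)$ is equivalent to the conjecture in degrees $i\geq1$. These imply the case $i=0$, since $R[u^{\pm1}]$ is again regular and finitely generated, and $K_0(R)$ is a direct summand of $K_1(R[u^{\pm1}])$.
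\end{proof}

\begin{remark}
Combining Theorem~\ref{thm:K} with \cite{BMW}, for $n\geq2$ the group $\SL_m(\Z[t])$ is of type $\F_n$ when $m\geq n^4+n+7$, and is not when $2\leq m\leq n+1$. We have not optimised the first bound. Our induction spends $b+1$ new coordinates in each degree, and $b$ grows with $n$, so it does not show that the true threshold is linear in $n$.
\end{remark}

\section{Linear containers}\label{sec:embedding}

A finitely generated linear group lies in $\GL_d(R)$ for some finitely generated domain $R$. Applying Theorem~\ref{thm:K} to $R$ or to a regular localisation of it would require Bass's conjecture. We avoid this by restricting scalars to a polynomial ring.

\begin{lemma}\label{lem:normalisation}
Let $G\leq\GL_d(K)$ be finitely generated. Then $K$ contains a polynomial ring $R=\mathcal O[y_1,\dots,y_r]$, where $r\geq0$ and $\mathcal O$ is $\Z[1/N]$ or $\mathbb F_p$, such that $G$ embeds into $\SL_m(R)$ for all sufficiently large $m$.
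\end{lemma}

\begin{proof}
Let $K_0$ be the prime field. We may assume that the field $K$ is finitely generated, so that it is a finite extension of a purely transcendental field $K_0(x_1,\dots,x_r)$. By restriction of scalars, $G$ is linear over the latter. Taking a common denominator for the entries of a finite symmetric generating set, we embed $G$ into $\GL_{d'}(S)$, where
\[S=K_0[x_1,\dots,x_r,1/h]=K_0[x_1,\dots,x_r,u]/(uh-1)\]
for some non-zero polynomial $h$.

Choose an integer $c>\deg h+1$, and substitute $x_i=y_i+u^{c^i}$. The distinct monomials of $h$ acquire distinct degrees in $u$. So $uh-1$ becomes a polynomial in $u$ over $K_0[y_1,\dots,y_r]$, of positive degree and with leading coefficient in $K_0^\times$. Thus $S$ is free of finite rank over its polynomial subring $K_0[y_1,\dots,y_r]$. Restricting scalars again, we embed $G$ into $\GL_{d''}(K_0[y_1,\dots,y_r])$. By finite generation, the image lies in $\GL_{d''}(R)$ for some $R$ as in the statement. For $m>d''$, this embeds into $\SL_m(R)$ via $g\mapsto\mathrm{diag}(g,(\det g)^{-1},1,\dots,1)$.
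\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Let $G\leq\GL_d(K)$ be finitely generated, and take $R\leq K$ as in Lemma~\ref{lem:normalisation}. For large $m$, the subgroup $\SL_m(R)\leq\GL_m(K)$ contains a copy of $G$, and it is of type $\F_n$ by Corollary~\ref{cor:poly}.

If $K$ is algebraic over its prime field, then $r=0$. So $\SL_m(R)$ is either finite or equal to $\SL_m(\Z[1/N])$, and in both cases it is of type $\F_\infty$ \cite{BS}.

Otherwise, choose $t\in K$ transcendental over the prime field. The matrices $\mathrm{diag}(t,1)$ and $e_{12}(1)$ generate a copy of $\Z\wr\Z$ in characteristic $0$, and of $(\Z/p\Z)\wr\Z$ in characteristic $p$. By a theorem of Kropholler \cite{kropholler}, a linear group of type $\FP_\infty$ has finite rational cohomological dimension, and a bound on the orders of its finite subgroups. So it contains neither of these wreath products.
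\end{proof}

The obstruction just used leaves open a natural case in characteristic zero.

\begin{question}
Let $G$ be a finitely generated linear group over a field of characteristic zero, and suppose that $G$ has finite virtual cohomological dimension. Does $G$ embed into a linear group of type $\F_\infty$?
\end{question}

\footnotesize

\begin{thebibliography}{BMW10}

\bibitem[Bas64]{bass:stable}
H.~Bass, \emph{$K$-theory and stable algebra}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{22} (1964), 5--60.

\bibitem[Bas73]{bass:problems}
H.~Bass, \emph{Some problems in ``classical'' algebraic $K$-theory}, Algebraic $K$-theory II, Lecture Notes in Math., vol.~342, Springer, 1973, pp.~3--73.

\bibitem[Bau73]{baumslag}
G.~Baumslag, \emph{Subgroups of finitely presented metabelian groups}, J. Austral. Math. Soc. \textbf{16} (1973), 98--110.

\bibitem[BKW13]{BKW}
K.-U. Bux, R.~K\"ohl, and S.~Witzel, \emph{Higher finiteness properties of reductive arithmetic groups in positive characteristic: the rank theorem}, Ann. of Math. (2) \textbf{177} (2013), 311--366.

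\bibitem[BM]{BM}
L.~Bartholdi and R.~Mikhailov, \emph{Every countable group embeds in a group of type $\mathrm{FP}_n$}, arXiv:2609.37562.

\bibitem[BMW10]{BMW}
K.-U. Bux, A.~Mohammadi, and K.~Wortman, \emph{$\mathrm{SL}_n(\mathbb Z[t])$ is not $\mathrm{FP}_{n-1}$}, Comment. Math. Helv. \textbf{85} (2010), 151--164.

\bibitem[Bro87]{brown87}
K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987), 45--75.

\bibitem[Bro94]{brown}
K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics, vol.~87, Springer, 1994.

\bibitem[BS76]{BS}
A.~Borel and J.-P. Serre, \emph{Cohomologie d'immeubles et de groupes $S$-arithm\'etiques}, Topology \textbf{15} (1976), 211--232.

\bibitem[Cha84]{charney}
R.~Charney, \emph{On the problem of homology stability for congruence subgroups}, Comm. Algebra \textbf{12} (1984), 2081--2123.

\bibitem[FFZ]{FFZ}
F.~Fournier-Facio and M.~C.~B. Zaremsky, \emph{Finiteness properties and Higman's rope trick}, arXiv:2607.21727.

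\bibitem[Hig61]{higman}
G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

\bibitem[KdS07]{KdS}
D.~H. Kochloukova and F.~S.~M. da~Silva, \emph{Embedding homological properties of metabelian discrete groups: the general case}, J. Group Theory \textbf{10} (2007), 505--529.

\bibitem[KM99]{KMc}
S.~Krsti\'c and J.~McCool, \emph{Presenting $\mathrm{GL}_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

\bibitem[KM18]{KMu}
P.~H. Kropholler and J.~P. Mullaney, \emph{Homological finiteness conditions for a class of metabelian groups}, Bull. Lond. Math. Soc. \textbf{50} (2018), 17--25.

\bibitem[Kro93]{kropholler}
P.~H. Kropholler, \emph{On groups of type $(\mathrm{FP})_\infty$}, J. Pure Appl. Algebra \textbf{90} (1993), 55--67.

\bibitem[Lea18]{leary}
I.~J. Leary, \emph{Subgroups of almost finitely presented groups}, Math. Ann. \textbf{372} (2018), 1383--1391.

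\bibitem[Mil71]{milnor}
J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Annals of Mathematics Studies, vol.~72, Princeton University Press, 1971.

\bibitem[Ope]{OAI}
OpenAI, \emph{A universal group of type $F_\infty$}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Qui72]{quillen:finite}
D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. (2) \textbf{96} (1972), 552--586.

\bibitem[Qui73a]{quillen:integers}
D.~Quillen, \emph{Finite generation of the groups $K_i$ of rings of algebraic integers}, Algebraic $K$-theory I, Lecture Notes in Math., vol.~341, Springer, 1973, pp.~179--198.

\bibitem[Qui73b]{quillen:higher}
D.~Quillen, \emph{Higher algebraic $K$-theory: I}, Algebraic $K$-theory I, Lecture Notes in Math., vol.~341, Springer, 1973, pp.~85--147.

\bibitem[RS76]{RS}
U.~Rehmann and C.~Soul\'e, \emph{Finitely presented groups of matrices}, Algebraic $K$-theory (Evanston, 1976), Lecture Notes in Math., vol.~551, Springer, 1976, pp.~164--169.

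\bibitem[RWW17]{RWW}
O.~Randal-Williams and N.~Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. \textbf{318} (2017), 534--626.

\bibitem[Vas69]{vaserstein}
L.~N. Vaserstein, \emph{On the stabilization of the general linear group over a ring}, Math. USSR-Sb. \textbf{8} (1969), 383--400.

\bibitem[vdK76]{vdK:K2}
W.~van~der Kallen, \emph{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{9} (1976), 503--515.

\bibitem[vdK80]{vdK:homology}
W.~van~der Kallen, \emph{Homology stability for linear groups}, Invent. Math. \textbf{60} (1980), 269--295.

\bibitem[Wei13]{weibel}
C.~A. Weibel, \emph{The $K$-book: an introduction to algebraic $K$-theory}, Graduate Studies in Mathematics, vol.~145, American Mathematical Society, 2013.

\end{thebibliography}

\end{document}
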